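\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathbb{I}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Symp}{Sp}

\title[Heights of isogeny factors]{Heights of isogeny factors and
exceptional integrability in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

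\begin{document}

\begin{abstract}
How small can the height of an isogeny factor be, when an abelian variety
moves in a given family? We show that the Faltings height of a fibre is
bounded linearly by the height and the logarithmic degree of any abelian
subvariety which does not stay constant along a curve in the base. The
family is arbitrary. In particular, on a dense open subset of
$\mathcal{M}_g$ the height of a curve is controlled by any
three-dimensional factor of its Jacobian. We deduce results on likely and
unlikely intersections in every dimension, and on the integration of a
family of algebraic functions in terms of given abelian integrals.
\end{abstract}

\maketitle

\leftline{\bf Contents}

\medskip

1. Introduction and main results

2. The Lie algebra over Siegel space

3. The height inequality

4. Isogeny factors

5. Ax-Schanuel and rigidity

6. Counting fibres with a special factor

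7. Exceptional integrability in families

\ \ \, References

\section{Introduction and main results}

Suppose that an abelian variety $A$ occurs in one fibre of a family of
abelian varieties. What does $A$ tell us about that fibre?

The question arises in integration in finite terms. Pila and Tsimerman
\cite{PT} showed that an abelian integral can be expressed in terms of given
ones, and their inverses, only by means of correspondences between the
underlying curves. So, in a family of curves, non-elementary integrals can
be so expressed only where the Jacobian acquires a prescribed factor. The
complementary factor is unconstrained, and one might expect the height of
such a fibre to be unconstrained too. We show that it is bounded in terms of
the prescribed factor, unless the fibre can be moved with that factor held
fixed.

Let $\A_g$ be the moduli space, over $\Qb\subset\C$, of principally
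polarized abelian varieties of dimension $g$ with level $3$ structure. Write
$X_s$ for the abelian variety at $s$. Subvarieties are irreducible, locally
closed and, unless we say otherwise, defined over $\Qb$. Homomorphisms and
isogeny factors are geometric unless a field is named. We put
$h(A)=\max(1,h_F(A))$, where $h_F$ is the stable Faltings height. For an
abelian subvariety $A\subset X_s$, we let $\deg A$ be the Euler
characteristic of the restricted polarization.

\begin{definition*}
Let $V\subset\A_g$ be a subvariety, $s\in V(\C)$, and $A\subset X_s$ an
abelian subvariety. We say that $A$ \emph{persists} along a holomorphic germ
$\gamma:(\C,0)\to(V,s)$ if the inclusion of $A$ extends to a holomorphic
family of homomorphisms $A\to X_{\gamma(t)}$. We say that $A$ is
\emph{rigid in $V$} if it persists along no non-constant germ.
\end{definition*}

Our main result needs no assumption on the dimension, the monodromy or the
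degenerations of the family.

\begin{thm}\label{main}
For every subvariety $V\subset\A_g$ there is a constant $C$ such that
\[
h(X_s)\le C\big(h(A)+\log\deg A\big)
\]
for all $s\in V(\Qb)$ and all abelian subvarieties $A\subset X_s$ which are
rigid in $V$.
\end{thm}

The locus in $\A_g$ along which a subvariety of dimension $a$ persists is a
component of a Hecke translate of $\{\mathrm{point}\}\times\A_{g-a}$. Its
codimension is
\[
\delta(a)=\frac{a(2g-a+1)}2 .
\]
Theorem \ref{main} bounds the heights of the isolated points in which these
loci meet $V$. On a component of positive dimension the height is of course
unbounded.

For intersections with algebraic subgroups of a torus, the corresponding
statement is Habegger's Bounded Height Theorem \cite{Hab09}. For a curve in
$Y(1)^2$ meeting the modular curves, Habegger \cite{Hab10} conjectured a
bound logarithmic in the degree, and proved it for asymmetric curves. Orr
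\cite{Orr21} extended this to asymmetric curves in $\A_g\times\A_g$. In
general, the arithmetic B\'ezout theorem gives a bound polynomial in the
degree; see \cite{BBDU}. Theorem \ref{main} gives the logarithmic bound for
the loci above, in every dimension and uniformly in $A$. A logarithm can be
absorbed by the isogeny estimates of Masser and W\"ustholz, and this leads
to the next statement.

\begin{definition*}
A subvariety of $\A_g$ is \emph{generic} if it has positive dimension and
lies in no proper special subvariety.
\end{definition*}

\begin{thm}\label{factor}
Let $1\le a\le g$, and let $V\subset\A_g$ be generic with
$\dim V\le\delta(a)$. There are a dense Zariski open $V^\circ\subset V$ and
a constant $C$ with the following property. Let $s\in V^\circ(\Qb)$, let $A$
be an isogeny factor of $X_s$ of dimension at least $a$, and suppose that
$s$ and $A$ are defined over a number field of degree $D$. Then
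\[
h(X_s)\le C\big(h(A)+\log D\big),
\]
and there is an isogeny $A\times A'\to X_s$ of degree at most
$\big(2Dh(A)\big)^C$.
\end{thm}

The condition on $\dim V$ is best possible. When $\dim V=\delta(a)$, every
$A$ of dimension $a$ is a factor of a dense set of fibres (Lemma
\ref{dense}), so the theorem concerns intersections which are not unlikely.
Since $\delta(3)=3g-3$, this case includes the moduli space of curves.

\begin{cor}\label{curves}
Let $g\ge3$. There are a dense Zariski open
$\mathcal{M}_g^\circ\subset\mathcal{M}_g$ and a constant $C$ such that the
following hold for every number field $k$.

\smallskip\noindent
{\rm 1.} Let $Y/k$ be a curve in $\mathcal{M}_g^\circ$, and $A/k$ an isogeny
factor of $\Jac Y$ with $\dim A\ge3$. Then
$h(\Jac Y)\le C\big(h(A)+\log[k:\Q]\big)$.

\smallskip\noindent
{\rm 2.} Fix a finite set of places of $k$. Up to isomorphism over $\Qb$,
there are only finitely many curves $Y/k$ in $\mathcal{M}_g^\circ$ such that
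$\Jac Y$ has an isogeny factor $A/k$ of dimension at least $3$ with good
reduction outside this set.
\end{cor}

Thus on $\mathcal{M}_g^\circ$ the Shafarevich conjecture, proved by Faltings
\cite{Fal}, requires good reduction of only a three-dimensional piece of the
Jacobian.

We turn to unlikely intersections. Let $\Omega$ be the bundle on $\A_g$ with
fibres $\Omega_s=H^0(X_s,\Omega^1)$. For an abelian subvariety
$A\subset X_s$ with orthogonal complement $A^\perp$, let
$U(A)\subset\Omega_s$ be the space of forms pulled back from $X_s/A^\perp$.
This quotient is isogenous to $A$. We write $\Gr_a$ for the Grassmann bundle
of $a$-dimensional subspaces.

\begin{definition*}
Fix an abelian variety $A_0$ over $\Qb$, possibly zero. An abelian variety
is \emph{$A_0$-special} if each of its simple factors either has complex
multiplication (CM) or is an isogeny factor of $A_0$.
\end{definition*}

\begin{thm}\label{zp}
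Let $1\le a\le g$, and let $V\subset\A_g$ be generic.

\smallskip\noindent
{\rm 1.} Suppose $\dim V<\delta(a)$. Then the points $s\in V(\C)$ for which
$X_s$ has an $A_0$-special abelian subvariety of dimension at least $a$ are
not Zariski dense in $V$.

\smallskip\noindent
{\rm 2.} Suppose $\dim V=\delta(a)$, and let $W$ be a proper Zariski closed
subset of $\Gr_a(\Omega|_V)$, defined over $\Qb$. Then the points
$s\in V(\C)$ for which $X_s$ has an $A_0$-special abelian subvariety $A$ of
dimension $a$ with $U(A)\in W$ are not Zariski dense in $V$.
\end{thm}

Part 1 is predicted by the Zilber-Pink conjecture. For $a=g$ it is known
from the work of Tsimerman \cite{Tsi}, Orr \cite{Orr15} and Richard-Yafaev
\cite{RY} on the Andr\'e-Oort and Andr\'e-Pink-Zannier conjectures. For
$g=2$, $a=1$ and $A_0=0$ it is the $E\times\mathrm{CM}$ problem for curves,
settled by Daw-Orr \cite{DO} under a degeneration hypothesis and by OpenAI
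\cite{OAI1} in general. A preprint of OpenAI on the full Zilber-Pink
conjecture \cite{OAI2} is cited in \cite{ADEF}. The full conjecture would
imply part 1. We have not seen that preprint, and use nothing from it.
Theorems \ref{main} and \ref{factor} and part 2 above are of a different
nature, since they apply to intersections of complementary dimension, which
the conjecture does not restrict.

Finally we return to integration. Let $S$ be a set of pairs, each consisting
of a smooth projective curve and a meromorphic differential on it. We use
the term \emph{$S$-integrable} in the sense of \cite{PT}: a primitive can be
built from algebraic functions and from the primitives of members of $S$ and
their inverses. A differential is \emph{elementary} if it has the form
$df_0+\sum c_i\,df_i/f_i$, with rational functions $f_i$ and constants
$c_i$. Call a family of smooth projective curves over an irreducible base
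\emph{generic} if, after adding a level structure, the Jacobians define a
dominant, generically finite map to a generic subvariety of $\A_g$.

\begin{thm}\label{integration}
Let $Y\to B$ be a generic family of curves of genus $g$, and $S$ a finite
set of pairs, all defined over $\Qb$. Let $1\le a\le g$, and suppose that
all simple factors of the Jacobians of the curves in $S$ have dimension at
least $a$.

\smallskip\noindent
{\rm 1.} Suppose $\dim B<\delta(a)$. Then, for $b\in B(\C)$ outside a proper
Zariski closed subset, every $S$-integrable differential on $Y_b$ is
elementary.

\smallskip\noindent
{\rm 2.} Suppose $\dim B=\delta(a)$. There is a constant $C$ such that, for
$b\in B(\C)$ outside a proper Zariski closed subset, if $Y_b$ carries a
non-elementary $S$-integrable differential then $b$ is algebraic and
$h(\Jac Y_b)\le C\log\big(2[\Q(b):\Q]\big)$.

\smallskip\noindent
{\rm 3.} Suppose $\dim B\le\delta(a)$ and $a<g$. Let $\omega\ne0$ be a
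regular relative differential on $Y/B$, defined over $\Qb$. Then the
$b\in B(\C)$ for which $\omega_b$ is $S$-integrable are not Zariski dense.

\smallskip\noindent
For $a=1$, parts {\rm 1} and {\rm 3} remain true if all differentials on all
curves with CM Jacobian are added to $S$.
\end{thm}

The elementary specializations in a pencil were described by Masser and
Zannier \cite{MZ}. The non-elementary ones are treated in
\cite[Theorem 8.1]{PT} for pencils which are not weakly special, when the
curves in $S$ have genus $g$ and simple Jacobian, so that no complementary
factor occurs.

The idea behind Theorem \ref{main} is to measure $s$ through the subspace
$\Lie A\subset\Lie X_s$. The height of this subspace is at most about
$h_F(A)$. It is attached to a line bundle on a Grassmann bundle whose
curvature is semipositive, by Griffiths \cite{Gri}, and vanishes only in
directions in which $A$ persists. Rigidity therefore makes the line bundle
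big. The passage from a semipositive form to a height inequality is modelled
on the use of the Betti form by Dimitrov-Gao-Habegger \cite{DGH} and
Yuan-Zhang \cite{YZ}. We do not compute the constants.

In \S2 we carry out the curvature computation, and in \S3 we prove Theorem
\ref{main}. In \S4 we combine it with isogeny estimates. In \S5 we use
Ax-Schanuel to verify rigidity in generic families, which gives Theorem
\ref{factor} and its corollary. Theorem \ref{zp} is proved in \S6 by the
Pila-Zannier method, and Theorem \ref{integration} in \S7.

\section{The Lie algebra over Siegel space}

Let $\pi:\HH_g\to\A_g(\C)$ be the uniformization by Siegel's upper half
space. A tilde denotes pull-back by $\pi$. For $\tau\in\HH_g$ put
$y=\operatorname{Im}\tau$. The fibre $X_\tau=\C^g/(\Z^g+\tau\Z^g)$ has Lie
algebra $\C^g$, with Riemann form
\[
\langle v,v'\rangle=v'^{*}y^{-1}v .
\]
The kernel of $H_1(X_\tau,\C)=\C^{2g}\to\Lie X_\tau$ is the Lagrangian
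subspace
\[
F_\tau=\{(\tau w,-w):w\in\C^g\}.
\]
The symplectic form identifies $F_\tau$ with $\Omega_{\pi(\tau)}$. To a
complex subspace $P\subset\Lie X_\tau$ we attach
\[
U(P)=\{(\tau w,-w):w\in y^{-1}\overline P\}\subset F_\tau .
\]
Under $\C^{2g}=F_\tau\oplus\overline{F_\tau}$, the real vector with image
$v\in\Lie X_\tau$ has first component $(\tau w,-w)/2i$, where
$w=y^{-1}\bar v$. Hence $U(P)=F_\tau\cap T_\C$, where $T\subset\R^{2g}$ is
the real subspace corresponding to $P$. For $P=\Lie A$ this is the space
$U(A)$ of \S1. Put
\[
Z_U=\{\tau'\in\HH_g:U\subset F_{\tau'}\}.
\]
If $U=U(P)$ has dimension $a$, then $Z_U$ is cut out by the equations
$(\tau'-\tau)w=0$ for $w\in y^{-1}\overline P$. So it has codimension
$\delta(a)$.

\begin{lemma}\label{rigid}
An abelian subvariety $A\subset X_\tau$ is rigid in $V$ if and only if
$\tau$ is an isolated point of $\widetilde V\cap Z_{U(A)}$.
\end{lemma}

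\begin{proof}
A family of homomorphisms is constant on homology. The inclusion
$H_1(A,\Z)\to\Z^{2g}$ comes from a homomorphism $A\to X_{\tau'}$ exactly
when it sends the kernel of $H_1(A,\C)\to\Lie A$ into $F_{\tau'}$. That
kernel is $U(A)$.
\end{proof}

Let $G_a=\Gr_a(\Lie X|_V)$ be the variety of pairs $(s,P)$ with $s\in V$ and
$P\subset\Lie X_s$ of dimension $a$. The Riemann forms metrize the line
bundle $\det P^\vee$ on $G_a$. Its curvature form is
\[
\theta=\frac{i}{2\pi}\partial\bar\partial\varphi,\qquad
\varphi=\log\det\big(\langle v_j,v_k\rangle\big),
\]
where $v_1,\dots,v_a$ is a local holomorphic frame of $P$. On
$\widetilde G_a$ we also have the real analytic map
$\beta:(\tau,P)\mapsto U(P)\in\Gr_a(\C^{2g})$.

\begin{lemma}\label{curvature}
The form $\theta$ is semipositive, and $d\beta$ kills every tangent vector
on which $\theta$ vanishes.
\end{lemma}

\begin{proof}
Restrict to a holomorphic curve $t\mapsto(\tau(t),P(t))$. For a holomorphic
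vector $v(t)$ put $\nabla v=v'+\frac i2\tau'y^{-1}v$. Since
$\partial_ty=\tau'/2i$, we find
\[
\partial_t\langle v_1,v_2\rangle=\langle\nabla v_1,v_2\rangle,\qquad
\partial_{\bar t}\partial_t\|v\|^2
=\|\nabla v\|^2+\tfrac14\|\tau'y^{-1}\bar v\|^2 .
\]
Choose a frame $v_j$ of $P$ which is orthonormal at $t=0$. By adding terms
$t\sum_kc_{jk}v_k$ with constant $c_{jk}$, arrange that $\nabla v_j\perp P$
at $t=0$. The first derivatives of the Gram matrix then vanish at $0$, so at
that point
\[
\partial_{\bar t}\partial_t\varphi
=\sum_j\Big(\|\nabla v_j\|^2+\tfrac14\|\tau'w_j\|^2\Big),
\qquad w_j=y^{-1}\bar v_j .
\]
This is non-negative. Suppose that it is zero, and let a dot denote the
derivative along real $t$ at $0$. Using
$\dot y=(\tau'-\overline{\tau'})/2i$ and $\tau'w_j=0$, we get
\[
\dot w_j=y^{-1}\big(\overline{v_j'}-\dot y\,w_j\big)
=y^{-1}\overline{\nabla v_j}=0 .
\]
So the vectors $(\tau w_j,-w_j)$, which span $U(P)$, have derivative zero.
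\end{proof}

\begin{lemma}\label{degenerate}
Let $W\subset G_a$ be a subvariety of positive dimension which contains a
point $(s,\Lie A)$ with $A$ rigid in $V$. Then $\theta|_W$ is positive
definite at some smooth point of $W$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{curvature}, $d\beta$ has a kernel at every smooth
point of $\widetilde W$. On the dense open set where its rank is locally
constant, the fibres of $\beta$ are then manifolds of positive dimension.
Now $P$ is determined by $\tau$ and $U(P)$. Hence, for a dense set of
$(\tau,P)\in\widetilde W$, the point $\tau$ is not isolated in
$\widetilde V\cap Z_{U(P)}$.

The sets $\widetilde V\cap Z_U$ are the fibres of the holomorphic map
\[
\{(\tau,U):\tau\in\widetilde V,\ U\subset F_\tau\}\longrightarrow
\Gr_a(\C^{2g}),
\]
so their local dimension is upper semicontinuous in $(\tau,U)$. As $\beta$
is continuous, the same conclusion holds at every point of $\widetilde W$.
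This contradicts Lemma \ref{rigid}.
\end{proof}

\section{The height inequality}

Let $z=(s,P)\in G_a(\Qb)$. Choose a number field $k$ over which $z$ is
defined and $X_s$ is semistable, and let $\mathcal{N}$ be the N\'eron model
of $X_s$. The Riemann forms at the complex embeddings of $k$ make
$P\cap\Lie\mathcal{N}$ a hermitian $\mathcal{O}_k$-module. Put
\[
\ell(z)=-\frac{1}{[k:\Q]}\,\widehat{\deg}\big(P\cap\Lie\mathcal{N}\big).
\]
This does not depend on $k$.

\begin{lemma}\label{small}
If $A\subset X_s$ is an abelian subvariety, then
\[
\ell(s,\Lie A)\le h_F(A)+\tfrac12\log\deg A+O_g(1).
\]
\end{lemma}

\begin{proof}
Enlarge $k$ so that $A$ is defined over it. Then $A$ is semistable. Let
$\mathcal{N}_A$ be its N\'eron model. By the N\'eron property,
$\Lie\mathcal{N}_A$ is a submodule of finite index in
$\Lie A\cap\Lie\mathcal{N}$. So $\ell(s,\Lie A)$ is at most the normalized
degree of $\det(\Lie\mathcal{N}_A)^\vee$ for the restricted Riemann forms.
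For these forms $A(\C)$ has volume $\deg A$ at each embedding. Hence the
Faltings norm of a top form is $(\deg A)^{1/2}$ times its norm for the
Riemann form, up to a factor depending only on $\dim A$.
\end{proof}

\begin{prop}\label{big}
Let $W\subset G_a$ be a subvariety of positive dimension, and suppose that
$\theta|_W$ is positive definite at some smooth point. Then there is a
constant $C$ such that $h(X_s)\le C\max(1,\ell(z))$ for all $\Qb$-points
$z=(s,P)$ of a dense Zariski open subset of $W$.
\end{prop}

\begin{proof}
{\bf Step 1: A model.}
By Gabber's lemma \cite[1.6]{Del}, an abelian scheme over a separated scheme
of finite type over $\Z$ extends, after a proper surjective base change, to
a semi-abelian scheme over a compactification. Apply this to a model of $W$,
and use Chow's lemma and a linear section to make the base projective and
generically finite over $W$. Then take closures of graphs, in order to
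extend the tautological subbundle and to resolve the singularities of the
generic fibre. We obtain a number field $K$ and the following objects:

\smallskip\noindent
(a) a flat projective $\mathcal{O}_K$-scheme $\mathcal{W}$ whose generic
fibre $\overline W$ is smooth and geometrically irreducible;

\smallskip\noindent
(b) a normal crossings divisor $E\subset\overline W$, and a dominant,
generically finite morphism $W'=\overline W\setminus E\to W$;

\smallskip\noindent
(c) a semi-abelian scheme $\mathcal{G}$ over $\mathcal{W}$ and a subbundle
$\mathcal{P}\subset\Lie\mathcal{G}$, extending the pull-backs of $X$ and $P$
to $W'$.

\smallskip\noindent
We may also suppose that $\overline W$ maps to a smooth toroidal
compactification of $\A_g$. Over $\overline W$, the scheme $\mathcal{G}$ is
then the pull-back of the universal semi-abelian scheme, by uniqueness of
such extensions \cite[I.2.7]{FC}.

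At each complex embedding of $K$ fix smooth metrics on $\Lie\mathcal{G}$ and
on $\mathcal{O}(E)$, such that $\lambda=-\log\|1_E\|\ge0$. The Riemann form
has logarithmic singularities along $E$, by \cite[Theorem 3.1]{Mum} and
\cite[VI.4]{FC}. That is, there is a constant $c$ such that
\begin{equation}\label{logsing}
\big|\log\|v\|-\log\|v\|_{\mathrm{smooth}}\big|\le c\log(2+\lambda)
\end{equation}
for all non-zero vectors $v\in\Lie\mathcal{G}$ over $W'$.

\medskip\noindent
{\bf Step 2: The line bundle $L=\det\mathcal{P}^\vee$ is big on
$\overline W$.}
Near a point of $E$, take a local equation $f$ of $E$ and a frame of
$\mathcal{P}$, and form the function $\varphi$ of \S2. Off $E$ it is
plurisubharmonic, by Lemma \ref{curvature}. By \eqref{logsing},
$\varphi+\epsilon\log|f|$ is locally bounded above for each $\epsilon>0$,
and so extends plurisubharmonically across $E$. Apply the maximum principle
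on a polydisc whose distinguished boundary avoids $E$, and let
$\epsilon\to0$. This shows that $\varphi$ itself is locally bounded above,
so it extends too.

Thus $c_1(L)$ contains a closed positive current which equals $\theta$ on
$W'$. By Boucksom \cite[Theorem 1.2]{Bou}, the volume of a line bundle is at
least the integral of the top power of the absolutely continuous part of any
such current. Hence $\operatorname{vol}(L)\ge\int_{W'}\theta^{\dim W}>0$.

\medskip\noindent
{\bf Step 3: Heights.}
Let $H$ be ample on $\overline W$, with a height $h_H\ge1$. Let $h_L$ be the
height defined by the model $\mathcal{P}$ and the smooth metrics. Since $L$
is big, $mL-H$ is effective for some $m>0$. So
\begin{equation}\label{siu}
h_H\le m\,h_L+O(1)
\end{equation}
on a dense open subset of $W'$.

Let $z\in W'(k)$. It extends to an $\mathcal{O}_k$-point of $\mathcal{W}$.
The pull-back of $\mathcal{G}$ along this point is semi-abelian, so it is
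the identity component of $\mathcal{N}$. The pull-back of $\mathcal{P}$ is
saturated, so it is $P\cap\Lie\mathcal{N}$. Therefore $h_L(z)$ and $\ell(z)$
differ only through the metrics. The average of $\lambda(z^\sigma)$ over the
embeddings $\sigma:k\to\C$ is at most $h_E(z)+O(1)\ll h_H(z)$. By
\eqref{logsing} and the concavity of the logarithm,
\[
|h_L(z)-\ell(z)|\ll\log\big(2+h_H(z)\big).
\]
With \eqref{siu} this gives $h_H(z)\ll\max(1,\ell(z))$. The same comparison
of metrics, applied to $\det(\Lie\mathcal{G})^\vee$, gives
$h(X_s)\ll h_H(z)$. Finally, the image of a dense open subset of $W'$
contains a dense open subset of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $a$, and let $R\subset G_a(\Qb)$ be the set of points $(s,\Lie A)$ with
$A$ rigid in $V$ of dimension $a$. We claim that, for each closed subvariety
$W\subset G_a$, we have $h(X_s)\ll_W\max(1,\ell(z))$ on $R\cap W$. This is
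clear if $W$ is a point or if $R\cap W$ is empty. Otherwise Lemma
\ref{degenerate} and Proposition \ref{big} prove it on a dense open subset
of $W$, and induction on the dimension deals with the components of the
complement. Now take $W=G_a$ and apply Lemma \ref{small}.
\end{proof}

\section{Isogeny factors}

We use some standard facts. The height $h_F$ is additive in products, is
invariant under duality, and is bounded below in terms of the dimension. It
changes by at most $\frac12\log\deg\phi$ under an isogeny $\phi$. All
homomorphisms between two abelian varieties are defined over an extension
whose degree is bounded in terms of the dimensions \cite{Sil}.

In each dimension, fix a finite union $\FF$ of translates of Siegel's
fundamental domain on which $\pi$ is surjective. The letter $c$ denotes
constants which may change from line to line.

\begin{lemma}\label{mw}
Let $X_1,X_2$ be principally polarized abelian varieties of dimension at
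most $n$ over a number field of degree $D$, and put
$\Delta=2D(h(X_1)+h(X_2))$. Choose symplectic bases of their homology with
period matrices in $\FF$. Then $\End(X_1\times X_2)\otimes\Q$ is spanned by
endomorphisms whose matrices have entries of size at most $\Delta^{c}$,
where $c=c(n)$.
\end{lemma}

\begin{proof}
The Rosati form on $\End(X_1\times X_2)$ is integral and positive definite.
Its discriminant is at most $\Delta^c$, by Masser-W\"ustholz \cite{MW}; see
\cite[Theorem 2.2]{BBDU} for this form of the statement. By Minkowski's
second theorem, there is a spanning set of elements of Rosati norm at most
$\Delta^c$. The Rosati norm is the Hilbert-Schmidt norm for the Riemann form
on real homology. The Gram matrix of the Riemann form has determinant $1$.
Its entries are at most $\Delta^c$, because by the matrix lemma \cite{Aut}
the period matrix of $X_i$ has entries $O(Dh(X_i))$. The claim follows.
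\end{proof}

For an abelian variety $A$, let $X_s[A]\subset X_s$ denote the sum of the
images of all homomorphisms $A\to X_s$.

\begin{prop}\label{isotypic}
Given a subvariety $V\subset\A_g$ and an integer $n$, there is a constant
$C$ with the following property. Suppose that $s\in V(\Qb)$ and an abelian
variety $A$ of dimension at most $n$ are defined over a number field of
degree $D$, and that $X_s[A]$ is rigid in $V$. Then
$h(X_s)\le C(h(A)+\log D)$.
\end{prop}

\begin{proof}
By Zarhin's trick, $B=(A\times A^\vee)^4$ has a principal polarization over
the same field. We have $h_F(B)=8h_F(A)$ and $X_s[B]=X_s[A]$. Apply Lemma
\ref{mw} to $X_s$ and $B$. It gives a homomorphism $\phi:B^m\to X_s$ with
image $X_s[A]$, where $m\le c$ and the matrix of $\phi$ has entries at most
$\Delta^c$.

Let $B''$ be the identity component of $\ker\phi$, and $B'$ its orthogonal
complement. By Cramer's rule, the rational homology groups of $B'$, $B''$
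and $X_s[A]$ have bases of integer vectors of size at most $\Delta^c$. Hence
$\deg X_s[A]\le\Delta^c$, and the isogenies $B'\times B''\to B^m$ and
$B'\to X_s[A]$ have degree at most $\Delta^c$. As $h_F(B'')$ is bounded
below,
\[
h_F(X_s[A])\le h_F(B')+c\log\Delta\le 8m\,h_F(A)+c\log\Delta .
\]
Theorem \ref{main} now gives
$h(X_s)\le c\big(h(A)+\log D+\log h(X_s)\big)$. The last term can be
absorbed into the left side.
\end{proof}

Fix $A_0$, and let $A_s$ be the largest $A_0$-special abelian subvariety of
$X_s$.

\begin{cor}\label{cm}
Given $V$ and $A_0$, there is a constant $C$ such that $h(X_s)\le(2D)^C$
whenever $s\in V(\Qb)$ has degree $D$ and $A_s$ is rigid in $V$.
\end{cor}

\begin{proof}
Pass to a field of degree at most $cD$ over which $A_0$, $X_s$ and all
endomorphisms of $X_s$ are defined. Over this field, each simple CM factor
of $X_s$ is isogenous to an abelian variety $B$ whose endomorphism ring is
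the maximal order of a CM field $\Phi$. Tsimerman \cite{Tsi} proved that the
field of moduli of such a $B$ has degree at least a constant times a
positive power of $|\operatorname{disc}\Phi|$, and that
$h_F(B)\ll_\epsilon|\operatorname{disc}\Phi|^\epsilon$, with constants
depending only on the dimension and $\epsilon$. So $h(B)\le(2D)^c$. Let $A$
be the product of $A_0$ with one such $B$ for each isogeny class of simple
CM factors. Then $A_s=X_s[A]$, and Proposition \ref{isotypic} applies.
\end{proof}

\begin{lemma}\label{algebraic}
Let $s\in V(\C)$. If $X_s$ has an $A_0$-special abelian subvariety $A$ which
is rigid in $V$, then $s\in V(\Qb)$.
\end{lemma}

\begin{proof}
The variety $A$ is the image of a homomorphism $B\to X_s$ with $B$ defined
over $\Qb$. This homomorphism spreads out over an \'etale neighbourhood of
$s$ in its Zariski closure over $\Qb$. So $A$ persists along that closure,
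which must therefore be a point.
\end{proof}

\section{Ax-Schanuel and rigidity}

Let $\Pi\to\A_g$ be the algebraic $\Symp_{2g}$-torsor, over $\C$, of
symplectic isomorphisms from $\C^{2g}$ to the de Rham homology of $X_s$.
Each $\tau\in\HH_g$ gives a point $p(\tau)\in\Pi$. We use the following case
of the Ax-Schanuel theorem for flat bundles.

\begin{thm}[\cite{BCFN}, \cite{BT}]\label{as}
Let $\Gamma\subset\HH_g$ be an irreducible germ of a complex analytic curve.
If the Zariski closure of $p(\Gamma)$ has dimension at most
$\dim\Symp_{2g}$, then $\pi(\Gamma)$ lies in a proper weakly special
subvariety of $\A_g$.
\end{thm}

Since the adjoint group of $\Symp_{2g}$ is simple, a proper weakly special
subvariety of positive dimension lies in a proper special subvariety.

Let $\II_a$ be the variety of isotropic subspaces of $\C^{2g}$ of dimension
$a$. It is homogeneous under $\Symp_{2g}$, and
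\[
\dim\II_a=\delta(a)+a(g-a).
\]
For $W\subset\Gr_a(\Omega)$ we regard $\widetilde W$ as a set of pairs
$(\tau,U)$ with $U\subset F_\tau$.

\begin{lemma}\label{arc}
Let $W\subset\Gr_a(\Omega)$ and $\Lambda\subset\II_a$ be locally closed
complex algebraic subsets with $\dim W+\dim\Lambda\le\dim\II_a$. Let
$(\tau(t),U(t))$ be a real analytic arc in $\widetilde W$, with
$U(t)\in\Lambda$ and $\tau(t)$ non-constant. Then the arc $\pi(\tau(t))$
lies in a proper special subvariety of $\A_g$.
\end{lemma}

\begin{proof}
Extend the arc locally to complex $t$. The points $p(\tau(t))$ lie in the
constructible set
\[
\{(s,p)\in\Pi:\ (s,pU)\in W\text{ for some }U\in\Lambda\}.
\]
For a given point of $W$ and a given $U$, the possible $p$ form a coset of
the stabilizer of $U$. So this set has dimension at most
\[
\dim W+\dim\Lambda+\dim\Symp_{2g}-\dim\II_a\le\dim\Symp_{2g}.
\]
Theorem \ref{as} proves the claim for a piece of the arc, and analytic
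continuation proves it for the whole.
\end{proof}

From now on \emph{definable} refers to the o-minimal structure
$\R_{\mathrm{an},\exp}$. The restriction of $\pi$ to $\FF$ is definable
\cite{PS}. Call $\tau$ \emph{exceptional} if $\pi(\tau)$ lies in a proper
special subvariety.

\begin{lemma}\label{baire}
If $\Theta\subset\HH_g$ is a definable set of exceptional points, then
$\pi(\Theta)$ lies in a finite union of proper special subvarieties.
\end{lemma}

\begin{proof}
Decompose $\Theta$ into finitely many analytic cells. There are only
countably many special subvarieties. By Baire's theorem, a non-empty open
part of each cell maps into a single proper one. By analytic continuation,
so does the whole cell.
\end{proof}

\begin{prop}\label{open}
Let $V$ be generic with $\dim V\le\delta(a)$. There is a dense Zariski open
$V^\circ\subset V$ such that $\tau$ is isolated in $\widetilde V\cap Z_U$
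whenever $\pi(\tau)\in V^\circ$ and $U\subset F_\tau$ has dimension at least
$a$. In particular, over $V^\circ$ all abelian subvarieties of dimension at
least $a$ are rigid in $V$.
\end{prop}

\begin{proof}
It is enough to consider $\dim U=a$. If $\tau$ is not isolated in
$\widetilde V\cap Z_U$, then a non-constant analytic arc in this set passes
through $\tau$. Lemma \ref{arc}, with $W=\Gr_a(\Omega|_V)$ and
$\Lambda=\{U\}$, shows that $\tau$ is exceptional.

The set of $\tau\in\FF\cap\widetilde V$ for which this happens for some $U$
is definable, since a neighbourhood of $\FF$ is covered by finitely many
translates of $\FF$. Remove from $V$ the special subvarieties given by Lemma
\ref{baire}. They are defined over $\Qb$, and none contains $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
Take $V^\circ$ from Proposition \ref{open}. Since $\dim X_s[A]\ge a$,
Proposition \ref{isotypic} gives the height bound. Over an extension of
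bounded degree, $X_s$ is isogenous to some $A\times A'$. By the isogeny
theorem \cite[Th\'eor\`eme 1.4]{GR}, there is an isogeny $A\times A'\to X_s$
of degree at most $(2Dh(X_s))^{c}$. Now insert the height bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
The Torelli locus has dimension $3g-3=\delta(3)$. It is generic because its
monodromy is Zariski dense in $\Symp_{2g}$. A level structure requires an
extension of bounded degree, so part 1 follows from Theorem \ref{factor}. In
part 2 there are finitely many possible $A$, by Faltings \cite{Fal}. So
$h(\Jac Y)$ is bounded, and we conclude by the Northcott property of $h_F$
and Torelli's theorem.
\end{proof}

We end this section by checking that the condition on the dimension is
sharp. Density statements of the following kind are well known; see
\cite{CP,ES}.

\begin{lemma}\label{dense}
Let $V$ be generic with $\dim V\ge\delta(a)$, and let $A$ be an abelian
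variety of dimension $a\le g$. The points $s$ for which $A$ is an isogeny
factor of $X_s$ are dense in $V(\C)$.
\end{lemma}

\begin{proof}
The non-exceptional points $\tau$ are dense in $\widetilde V$. Take one, and
a complex subvariety $V_1\subset V$ of dimension $\delta(a)$ through
$\pi(\tau)$. Choose $U\subset F_\tau$ of dimension $a$. By the first
paragraph of the proof of Proposition \ref{open}, $\tau$ is isolated in
$\widetilde V_1\cap Z_U$. The dimensions are complementary, so
$Z_{\gamma U}=\gamma Z_U$ meets $\widetilde V_1$ near $\tau$ for all
$\gamma\in\Symp_{2g}(\R)$ near $1$.

Take a fibre over $\HH_g$ containing a subvariety $A_1$ isogenous to $A$.
The group $\Symp_{2g}(\R)$ acts transitively on pairs $(\tau,U)$, and
$\Symp_{2g}(\Q)$ is dense in it. So we can choose $\gamma$ with $\gamma U$
in the $\Symp_{2g}(\Q)$-orbit of $U(A_1)$. Every fibre over $Z_{\gamma U}$
then has $A$ as an isogeny factor.
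\end{proof}

If $\dim V>\delta(a)$, the intersections $\widetilde V\cap Z_{\gamma U}$
have positive dimension. So, for $A$ over $\Qb$, every dense open subset of
$V$ contains a curve over $\Qb$ all of whose fibres have the factor $A$.
Such a curve has points of bounded degree and unbounded height, and the
conclusion of Theorem \ref{factor} fails.

\section{Counting fibres with a special factor}

Both parts of Theorem \ref{zp} come from the following statement.

\begin{prop}\label{count}
Let $V$ be generic with $\dim V\le\delta(a)$. Let
$W\subset\Gr_a(\Omega|_V)$ be Zariski closed and defined over $\Qb$, with
$\dim W<\dim\II_a$. Then
\[
\Sigma=\{s\in V(\C):\ \dim A_s=a,\ U(A_s)\in W\}
\]
is not Zariski dense in $V$.
\end{prop}

\begin{proof}
Replace $V$ by the open set of Proposition \ref{open}. Then $A_s$ is rigid
for $s\in\Sigma$. By Lemma \ref{algebraic} and Corollary \ref{cm}, each
$s\in\Sigma$ is algebraic and
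\begin{equation}\label{poly}
h(X_s)\le(2D)^c,\qquad D=[\Q(s):\Q].
\end{equation}
After an isogeny, $A_0$ is principally polarized. Let $n=\dim A_0$, fix a
period matrix $\tau_0\in\FF$ of $A_0$, and put $m=4gn$.

\medskip\noindent
{\bf Step 1: Integer parameters.}
Let $\xi=(\alpha,M_1,\dots,M_m)$ consist of a real $2g\times2g$ matrix and
$m$ real $2g\times2n$ matrices. Let $\mathcal{U}(\xi)$ be the set of
subspaces of $\C^{2g}$ of the form
\[
(\text{a sum of eigenspaces of }\alpha)+M_1F_{\tau_0}+\dots+M_mF_{\tau_0}.
\]
This set is finite, and the relation $U\in\mathcal{U}(\xi)$ is
semi-algebraic.

Let $s\in\Sigma$, and let $\tau\in\FF$ lie over $s$. We claim that
$U(A_s)\in\mathcal{U}(\xi)$ for some integral $\xi$ with entries at most
$(2D)^{\kappa}$, where $\kappa$ does not depend on $s$.

By \eqref{poly} and Lemma \ref{mw}, the spaces $\Hom(A_0,X_s)\otimes\Q$ and
$\End(X_s)\otimes\Q$ are spanned by integer matrices of size at most
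$(2D)^c$. Take $M_1,\dots,M_m$ to span the first space. Then
$\sum M_jF_{\tau_0}=U(X_s[A_0])$. By Cramer's rule, the centre of
$\End(X_s)\otimes\Q$ also has a basis of integer matrices of size at most
$(2D)^c$. Choose a combination $\alpha$ of these, with bounded integer
coefficients, on which the complex characters of the centre take distinct
values. The eigenspaces of $\alpha$ are then those of the centre. For an
isotypic component of $X_s$ with CM, the space $U$ is the sum of the
eigenspaces belonging to its CM type. Since $A_s$ is the sum of these
components and $X_s[A_0]$, the claim follows.

\medskip\noindent
{\bf Step 2: A definable set.}
The part of $\widetilde W$ over $\FF$ is definable. Indeed, by the
Kodaira-Spencer isomorphism, $U\mapsto\operatorname{Sym}^2U$ embeds
$\Gr_a(\Omega)$ in a Grassmann bundle of the cotangent bundle of $\A_g$, and
the derivative of $\pi$ is definable on $\FF$. So the set
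\[
\{(\xi,\tau,U):\ \tau\in\FF,\ (\tau,U)\in\widetilde W,\
U\in\mathcal{U}(\xi)\}
\]
is definable. Its fibre over each $\xi$ is discrete, by Proposition
\ref{open}, and hence finite. By cell decomposition, the set is a finite
union of graphs of continuous definable maps $(\tau_j,U_j)$ on definable
sets $\Xi_j$.

Apply the Pila-Wilkie theorem, in the form \cite[Theorem 3.6]{Pil}, to each
$\Xi_j$ with $\epsilon=1/(2\kappa)$. It gives finitely many definable
families of \emph{blocks} contained in $\Xi_j$, such that the rational
points of $\Xi_j$ of height at most $T$ lie in $O(T^\epsilon)$ of these
blocks. A block is a connected definable set which is open in a
semi-algebraic set. In particular, any two of its points are joined by a
semi-algebraic path inside it.

Let $\Theta$ be the union of the sets $\tau_j(Q)$, where $Q\subset\Xi_j$
runs over the blocks in these families on which $\tau_j$ is not constant.
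The set $\Theta$ is definable.

\medskip\noindent
{\bf Step 3: The points of $\Theta$ are exceptional.}
Let $Q$ be such a block and $\xi\in Q$. Take a semi-algebraic path $\xi(t)$
in $Q$, starting at $\xi$, along which $\tau(t)=\tau_j(\xi(t))$ is not
constant. Let $t_0$ be maximal such that $\tau(t)$ is constant on $[0,t_0]$.
By o-minimality, there is an interval $(t_0,t_1)$ on which $\tau(t)$ and
$U(t)=U_j(\xi(t))$ are real analytic. On it $\tau(t)$ is non-constant.

Since $U(t)\in\mathcal{U}(\xi(t))$, the spaces $U(t)$ lie in a
semi-algebraic set of real dimension at most $1$. So their complex Zariski
closure $\Lambda\subset\II_a$ has dimension at most $1$, and
$\dim W+\dim\Lambda\le\dim\II_a$. By Lemma \ref{arc}, the arc $\pi(\tau(t))$
lies in a proper special subvariety. By continuity, the point
$\tau(t_0)=\tau_j(\xi)$ is exceptional.

\medskip\noindent
{\bf Step 4: Galois conjugates.}
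By Lemma \ref{baire}, $\pi(\Theta)$ lies in a finite union $N$ of proper
special subvarieties. As $V$ is generic, it is not contained in $N$. Choose
a number field $K$ over which $V$, $W$, $N$ and $A_0$ are defined. Then
$\Sigma\setminus N$ is stable under $\operatorname{Gal}(\Qb/K)$.

Let $s\in\Sigma\setminus N$ have degree $D$. It has at least $D/[K:\Q]$
conjugates over $K$. By Step 1, each is of the form $\pi(\tau_j(\xi))$ with
$\xi\in\Xi_j$ integral of height at most $(2D)^\kappa$. These $\xi$ lie in
$O(D^{1/2})$ blocks. On each block which is needed, $\tau_j$ is constant,
because the conjugates of $s$ avoid $N$. So $D\ll D^{1/2}$, and $D$ is
bounded. By \eqref{poly} and the Northcott property, $\Sigma\setminus N$ is
finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zp}]
The function $\delta$ is strictly increasing on $\{1,\dots,g\}$. For part 1,
apply Proposition \ref{count} for each $a'$ with $a\le a'\le g$, taking
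$W=\Gr_{a'}(\Omega|_V)$. This has dimension
$\dim V+a'(g-a')<\dim\II_{a'}$. For part 2, the points with $\dim A_s>a$ are
not dense, by part 1. At the remaining points in question $A=A_s$, and
Proposition \ref{count} applies to the given $W$.
\end{proof}

\section{Exceptional integrability in families}

A correspondence between two smooth projective curves acts on meromorphic
differentials, by pull-back followed by trace. This action preserves regular
differentials, exact differentials and elementary differentials. We need
three facts.

\smallskip\noindent
(i) By \cite[Theorem 1.2]{PT}, an $S$-integrable differential is a linear
combination of exact differentials and of images of members of $S$ under
correspondences.

\smallskip\noindent
(ii) A correspondence which induces zero on Jacobians is, up to fibres, the
divisor of a rational function. By Abel's theorem it sends every meromorphic
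differential to an elementary one.

\smallskip\noindent
(iii) A regular elementary differential is zero. Indeed, write it as
$df_0+\sum c_i\,df_i/f_i$ with the $c_i$ linearly independent over $\Q$. As
there are no residues, the $f_i$ with $i>0$ are constant. Then $f_0$ has no
poles.

\begin{lemma}\label{abel}
Let $S$ be finite, and let $A_0$ be the product of the Jacobians of its
curves. Let $\omega$ be an $S$-integrable differential on a curve with
Jacobian $J$, and put $A=J[A_0]$. If $A=0$, then $\omega$ is elementary. If
$\omega$ is regular, then $\omega\in U(A)$.
\end{lemma}

\begin{proof}
The first assertion follows from (i) and (ii). For the second, choose a
correspondence $e$ from the curve to itself which induces a non-zero
multiple of the orthogonal projector onto $A^\perp$. Its composite with any
correspondence from a curve of $S$ induces zero on Jacobians. So $e\omega$
is elementary, by (i) and (ii), and hence zero, by (iii). Thus $\omega$
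vanishes on $\Lie A^\perp$, which means that $\omega\in U(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integration}]
After passing to a finite cover and shrinking, we may suppose that $B$ maps
with finite fibres onto a generic $V\subset\A_g$, and that $V=V^\circ$ in
Proposition \ref{open}. Write $s$ for the image of $b$. Let $A_0$ be as in
Lemma \ref{abel}. If $X_s[A_0]$ is non-zero, then it has dimension at least
$a$, and so it is rigid.

Suppose that $Y_b$ carries a non-elementary $S$-integrable differential.
Then $X_s[A_0]\ne0$, by Lemma \ref{abel}. Part 1 now follows from part 1 of
Theorem \ref{zp}. Part 2 follows from Lemma \ref{algebraic} and Proposition
\ref{isotypic}.

For part 3, shrink further so that $\omega_b\ne0$ for all $b$. If $\omega_b$
is $S$-integrable, then $\omega_b\in U(X_s[A_0])$, and so
$\dim X_s[A_0]\ge a$. Part 1 of Theorem \ref{zp} deals with the case
$\dim B<\delta(a)$, and with the points where $\dim X_s[A_0]>a$. For the
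rest, let $W\subset\Gr_a(\Omega|_V)$ be the Zariski closure of the set of
$(s,U)$ such that $\omega_b\in U$ for some $b$ over $s$. It has codimension
$g-a>0$, so part 2 of Theorem \ref{zp} applies.

Finally, let $a=1$ and add to $S$ the differentials on curves with CM
Jacobian. Each integration uses only finitely many members of $S$, and the
resulting subvariety $A$ in Lemma \ref{abel} is still $A_0$-special. So the
proofs of parts 1 and 3 are unchanged.
\end{proof}

\begin{remark}
Counting conditions suggests that part 3 should hold whenever
$\dim B<\delta(a)+g-a$. We have proved this for $a=g-1$, and otherwise only
for $\dim B\le\delta(a)$. Beyond that range the factors of dimension $a$ are
no longer rigid, and Theorem \ref{main} does not apply to them.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADEF} V. Aslanyan, G. A. Dill, S. Eterovi\'c and G. Fowler,
\emph{Generic Zilber-Pink for Shimura varieties}, arXiv:2612.22702.

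\bibitem{Aut} P. Autissier, \emph{Un lemme matriciel effectif pour les
vari\'et\'es ab\'eliennes principalement polaris\'ees}, Math. Z. 273 (2013).

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of
periods and the geometric Andr\'e-Grothendieck period conjecture}, Forum
Math. Sigma 13 (2025).

\bibitem{BBDU} G. Baldi, G. Binyamini, C. Daw and D. Urbanik, \emph{On the
likelihood of likely intersections}, arXiv:2612.07478.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo,
\emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.

\bibitem{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat.
J. Math. 13 (2002).

\bibitem{CP} E. Colombo and G. P. Pirola, \emph{Some density results for
curves with non-simple Jacobians}, Math. Ann. 288 (1990).

\bibitem{DO} C. Daw and M. Orr, \emph{Unlikely intersections with
$E\times\mathrm{CM}$ curves in $\A_2$}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
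(5) 22 (2021).

\bibitem{Del} P. Deligne, \emph{Preuve des conjectures de Tate et de
Shafarevitch}, S\'eminaire Bourbaki, expos\'e 616, Ast\'erisque 121--122
(1985).

\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in
Mordell-Lang for curves}, Ann. of Math. 194 (2021).

\bibitem{ES} S. Eterovi\'c and T. Scanlon, \emph{Likely intersections},
Forum Math. Sigma 13 (2025).

\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian
varieties}, Springer, 1990.

\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Polarisations et
isog\'enies}, Duke Math. J. 163 (2014).

\bibitem{Gri} P. Griffiths, \emph{Periods of integrals on algebraic
manifolds, III}, Publ. Math. IH\'ES 38 (1970).

\bibitem{Hab09} P. Habegger, \emph{On the bounded height conjecture}, Int.
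Math. Res. Not. (2009).

\bibitem{Hab10} P. Habegger, \emph{Weakly bounded height on modular curves},
Acta Math. Vietnam. 35 (2010).

\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for
abelian varieties}, Math. Z. 215 (1994).

\bibitem{MZ} D. Masser and U. Zannier, \emph{Torsion points, Pell's
equation, and integration in elementary terms}, Acta Math. 225 (2020).

\bibitem{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the
non-compact case}, Invent. Math. 42 (1977).

\bibitem{OAI1} OpenAI, \emph{The $E\times\mathrm{CM}$ component of
Zilber-Pink for curves in $\A_2$}, preprint, September 2026.

\bibitem{OAI2} OpenAI, \emph{Effective Zilber-Pink for mixed Shimura
varieties}, preprint, December 2026, as cited in \cite{ADEF}.

\bibitem{Orr15} M. Orr, \emph{Families of abelian varieties with many
isogenous fibres}, J. Reine Angew. Math. 705 (2015).

\bibitem{Orr21} M. Orr, \emph{Unlikely intersections with Hecke translates
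of a special subvariety}, J. Eur. Math. Soc. 23 (2021).

\bibitem{PS} Y. Peterzil and S. Starchenko, \emph{Definability of restricted
theta functions and families of abelian varieties}, Duke Math. J. 162
(2013).

\bibitem{Pil} J. Pila, \emph{O-minimality and the Andr\'e-Oort conjecture
for $\C^n$}, Ann. of Math. 173 (2011).

\bibitem{PT} J. Pila and J. Tsimerman, \emph{Ax-Schanuel and exceptional
integrability}, arXiv preprint, February 2022.

\bibitem{RY} R. Richard and A. Yafaev, \emph{Heights on `Hybrid orbits' in
Shimura varieties}, arXiv:2406.20013.

\bibitem{Sil} A. Silverberg, \emph{Fields of definition for homomorphisms of
abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem{Tsi} J. Tsimerman, \emph{The Andr\'e-Oort conjecture for $\A_g$},
Ann. of Math. 187 (2018).

\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on
quasi-projective varieties}, arXiv:2105.13587.

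\end{thebibliography}

\end{document}
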